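\documentclass[11pt]{amsart}
\usepackage[left=32mm,right=32mm,top=30mm,bottom=32mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\Prob}{\mathop{\rm Prob}\nolimits_{\rm WP}^g}
\newcommand{\E}{\mathbb{E}_{\rm WP}^g}
\newcommand{\lss}{\ell_{\rm sys}^{\rm sep}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}

\begin{document}

\title[The separating systole in large genus]{The limit law and the exponential moments of the separating systole in large genus}
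\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the separating systole of a Weil-Petersson random surface of genus $g$ has expected value $2\log g-4\log\log g+2\log(48\pi^2)-2\gamma_{E}+o(1)$, where $\gamma_E$ is Euler's constant. After centering, it converges to a reflected Gumbel law, and its moment generating function converges on the whole half-line where that of the limit is finite.
\end{abstract}

\maketitle

\section{Introduction}

Normalizing the Weil-Petersson volume turns the moduli space $\M_g$ of closed hyperbolic surfaces of genus $g$ into a probability space. Mirzakhani \cite{Mirz13} began the study of the geometry of its random points as $g\to\infty$. With Petri \cite{MP19}, she showed that the closed geodesics of bounded length form a Poisson process in the limit, and found the limit of the expected systole.

Separating curves appear only at a scale that grows with the genus. The \emph{separating systole} of $X\in\M_g$ is
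\[
\lss(X)=\min\{\ell_\gamma(X)\mid \gamma\subset X\text{ is a separating simple closed geodesic}\}.
\]
Mirzakhani proved that it typically exceeds $(2-\epsilon)\log g$. Nie, Wu and Xue \cite{NWX} proved that $\lss-(2\log g-4\log\log g)$ is bounded in probability. Since $\lss$ is unbounded on $\M_g$, this does not control its mean. Parlier, Wu and Xue \cite{PWX} dealt with that difficulty and obtained $\E[\lss]\sim2\log g$.

We determine the mean up to $o(1)$, along with the limit law and all exponential moments. Set
\[
a_g=2\log g-4\log\log g+2\log(48\pi^2).
\]

\begin{theorem}\label{mt-1}
For all $x,t\in\R$,
\begin{align*}
\lim_{g\to\infty}\Prob\big(\lss>a_g+x\big)&=\exp(-e^{x/2}),\\
\lim_{g\to\infty}\E\big[e^{t(\lss-a_g)}\big]&=\begin{cases}\Gamma(1+2t)&\text{if }t>-1/2,\\ +\infty&\text{if }t\le-1/2.\end{cases}
\end{align*}
All moments of $\lss-a_g$ converge to those of the limit law. In particular,
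\[
\E[\lss]=2\log g-4\log\log g+2\log(48\pi^2)-2\gamma_E+o(1),
\]
and the variance of $\lss$ tends to $2\pi^2/3$.
\end{theorem}

This will follow from a Poisson limit and two tail bounds.

\begin{theorem}\label{mt-2}
\begin{enumerate}
\item As $\gamma$ runs over the separating simple closed geodesics of $X$, the numbers $\ell_\gamma(X)-a_g$ form a point process which converges in distribution to the Poisson process on $\R$ of intensity $\frac12e^{x/2}dx$.
\item There is $C>0$ such that $\Prob(\lss\le a_g-x)\le Ce^{-x/2}$ for all $x\ge0$ and all large $g$.
\item For every $t>0$ there are $C_t$ and $g_t$ such that $\Prob(\lss>a_g+x)\le C_te^{-tx}$ for all $x\ge0$ and all $g\ge g_t$.
\end{enumerate}
\end{theorem}

The closest result of this kind concerns a different function, the non-simple systole. He, Shen, Wu and Xue \cite{HSWX} located it near $\log g-\log\log g$. Huang \cite{Huang} recently found its Poisson and Gumbel limits, its mean up to $o(1)$, and its exponential moments for exponents below some positive constant.

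To reach every positive exponent, we have to show that $\lss>(2+\epsilon)\log g$ has probability smaller than any power of $g$. We do so by computing all central moments of a count of one-holed tori. There are two obstacles. Twisting one torus around a very short geodesic creates many others, so the count must be truncated. Moreover, the central moments involve cancellations between volumes to arbitrarily high order in $1/g$.

Several ingredients have precedents. Resolving intersecting curves into the subsurface that they fill is the method of \cite{MP19,NWX}. Discarding subsurfaces that contain a curve below a growing threshold is done in \cite{HSWX,Huang}. Short geodesics are removed by inclusion-exclusion in \cite{LW,AM23}. Our cancellation estimate rests on the expansion of Mirzakhani and Zograf \cite{MZ}, and its proof is modeled on the discrete derivative estimates of Anantharaman and Monk \cite{AM22}. For the far tail, we replace the Cheeger constant argument of \cite{PWX} by a graph argument of Balacheff, Parlier and Sabourau \cite{BPS}.

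\subsection*{Plan of the paper.} Section \ref{pre} collects background, three geometric lemmas and a first moment bound. Section \ref{sec-diff} proves the cancellation estimate for volumes. Section \ref{sec-mom} computes the central moments of the number of tori. The two theorems are deduced in Section \ref{sec-proof}.

\section{Preliminaries}\label{pre}

Throughout, $g$ is large. Constants may depend on parameters that have been fixed, but never on $g$ or $X$. We write $O^*(f)$ for a quantity of absolute value at most $C(\log g)^Cf$, and $[k]$ for $\{1,\dots,k\}$.

\subsection{Hyperbolic surfaces}
A simple closed geodesic is \emph{short} if its length is at most $2\arcsinh1$. We use the following facts from \cite[Chapter 4]{Buser}. A simple closed geodesic of length $\ell$ has a collar of half-width $\arcsinh(1/\sinh(\ell/2))$, and disjoint geodesics have disjoint collars. Short geodesics are pairwise disjoint. Points outside their collars, called \emph{thick}, have injectivity radius at least $\arcsinh1>1/2$. The same holds for a surface with geodesic boundary once funnels are attached. By \cite[Lemma 6.6.4]{Buser}, a surface in $\M_g$ has at most $(g-1)e^{L+6}$ simple closed geodesics of length at most $L$ that are not short.

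A \emph{subsurface} of $X$ is always compact and embedded, with geodesic boundary; $X$ itself is allowed. A subsurface $Z$ has area $2\pi|\chi(Z)|$ and contains at most $3|\chi(Z)|$ disjoint simple closed geodesics, boundary included. A \emph{torus} means a subsurface that is a one-holed torus. By area, a torus has no proper subsurface. Hence a torus whose boundary lies in the interior of $Z$ lies in $Z$, and two distinct tori are either disjoint or have crossing boundaries.

Let $U\subset X$ be a connected finite union of subsurfaces (at least one), simple closed geodesics, and geodesic arcs with endpoints on the subsurfaces. Thicken $U$, fill in the complementary discs and annuli, and pull the remaining boundary curves tight. This standard construction (compare \cite[Section 3]{NWX}) gives the smallest subsurface $\spn U$ containing $U$, which we call its \emph{span}. The length $\ell(\partial\spn U)$ is at most the perimeter of $U$, in which geodesics and arcs count twice. Disjoint sets have spans with disjoint interiors. Finally, if $Z$ is a connected subsurface and $a$ is a simple geodesic arc outside $Z$ with endpoints on $\partial Z$, then
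\begin{equation}\label{arc}
|\chi(\spn{Z\cup a})|=|\chi(Z)|+1,\qquad \ell(\partial\spn{Z\cup a})\le\ell(\partial Z)+2\ell(a).
\end{equation}

The first lemma says that attaching an overlapping torus costs either extra area or boundary length.

\begin{lemma}\label{l-grow}
Let $Z$ be a connected subsurface and $T$ a torus such that $\partial T$ crosses $\partial Z$. Suppose that $\ell(\partial T)\le L$ and that all simple closed geodesics in $T$, boundary included, have length at least $\rho$. Then $Z'=\spn{Z\cup T}$ satisfies $|\chi(Z')|\ge|\chi(Z)|+1$ and $\ell(\partial Z')\le\ell(\partial Z)+L$. If $|\chi(Z')|=|\chi(Z)|+1$, then
\[
\ell(\partial Z')\le\ell(\partial Z)+\max\{L-\rho,\,2L/3\}.
\]
\end{lemma}

\begin{proof}
The area of $Z'$ is larger than that of $Z$, and
\[
\ell(\partial Z')\le\ell(\partial(Z\cup T))=\ell(\partial Z)+\ell(\partial T)-\ell(\partial(Z\cap T)).
\]
This gives the first two claims. If a component of $Z\cap T$ is not a disc, then its boundary contains a non-contractible simple curve of $T$. So $\ell(\partial(Z\cap T))\ge\rho$, and the last claim holds too.

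Suppose then that all components of $Z\cap T$ are discs and that $|\chi(Z')|=|\chi(Z)|+1$. The closure $P$ of $Z'\setminus Z$ has area $2\pi$. If it is a torus, then $\partial Z'\subset\partial Z$ and we are done. So let $P$ be a pair of pants. If $\partial T$ and $\partial Z$ meet in $2r$ points, then $\partial T\cap P$ consists of $r$ arcs, and $\partial Z\cap T$ consists of $r$ disjoint essential arcs of $T$. Each of the latter has $Z$ on one side and $P$ on the other.

We claim that $r\ge3$. One essential arc, or two non-parallel ones, cannot disconnect $T$. Two parallel arcs cut $T$ into a disc and an annulus, and the annulus must lie in $P$. The geodesic $c$ homotopic to its core then lies in the interior of $T$ and is a component of $\partial P\subset\partial Z\cup\partial Z'$. But $c\not\subset\partial Z$ because $Z\cap T$ consists of discs, and $c\not\subset\partial Z'$ because $T\subset Z'$. This proves the claim.

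Thus some arc $a$ of $\partial T\cap P$ has length at most $L/3$. Comparing areas gives $\spn{Z\cup a}=Z'$, and \eqref{arc} completes the proof.
\end{proof}

\begin{lemma}\label{l-count}
Let $W$ be a connected compact hyperbolic surface with non-empty geodesic boundary and $|\chi(W)|\le m$. Among its simple closed geodesics of length at most $R$, at most $C(1+R)^C$ cross no short geodesic of $W$. Here $C$ depends only on $m$.
\end{lemma}

\begin{proof}
Apart from at most $3m$ short or boundary curves, the geodesics in question consist of thick points. The cut locus of $\partial W$ is a spine of $W$, and its dual arcs cut $W$ into polygons (see \cite{Ush}). Adding diagonals, we get at most $3m$ arcs that cut $W$ into hexagons. Each is homotopic to the union of two shortest paths from a point of the spine to $\partial W$. A simple closed curve is determined by its intersection numbers with these arcs. So it suffices to show that a geodesic of length at most $R$, made of thick points, meets a shortest path $c$ to $\partial W$ at most $C(1+R)$ times.

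Parametrize $c$ by the distance to $\partial W$. Thick points of $c$ whose parameters are at least $1$, and differ pairwise by at least $1$, are centers of disjoint embedded discs of radius $1/2$ in $W$. By area, the thick points of $c$ are therefore covered by $O(m)$ subsegments of length at most $1/2$. Two geodesic segments of length at most $1/2$ that cross at a thick point meet nowhere else. The bound follows.
\end{proof}

\subsection{An upper bound for the separating systole}
The next lemma tolerates many very short geodesics. Its proof adapts that of \cite[Theorem 1.1]{BPS}, and ends with the commutator construction used in \cite{PWX}.

\begin{lemma}\label{l-det}
There is a universal constant $C_0$ with the following property. Let $u\ge1$, and suppose that the simple closed geodesics of $X\in\M_g$ shorter than $e^{-u}$ span a subspace of $H_1(X;\Z/2)$ of dimension at most $g/2$. Then $\lss(X)\le C_0u\log g$.
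\end{lemma}

\begin{proof}
Let $X'$ be the complement of the open collars of these geodesics. The image of $H_1(X';\Z/2)$ in $H_1(X;\Z/2)$ is the orthogonal of their span for the intersection form, so it has dimension at least $3g/2$.

Take a maximal subset of $X'$ whose points are pairwise at distance at least $1$ in $X$. It has $O(g)$ thick points. Each of the at most $3g-3$ remaining collars of short geodesics has width $O(u)$ and bounded circumference, so the set has $O(ug)$ points in all. Form the graph on this set whose edges are the geodesic segments of length at most $3$ between its points. Every loop in $X'$ is homotopic in $X$ to a loop of the graph. Keep a spanning forest and $\lceil3g/2\rceil$ further edges whose fundamental cycles are independent in $H_1(X;\Z/2)$. The resulting graph has $O(ug)$ edges, and its first homology injects into that of $X$.

A graph with $E$ edges and first Betti number $\beta\ge1$ has a cycle with $O(E\log(1+\beta)/\beta)$ edges (\cite{BS02}; see \cite[Section 2]{BPS}). Choose such a cycle, delete one of its edges, and repeat until $g+1$ cycles have been chosen. The Betti number stays at least $g/2$, so we obtain $g+1$ independent classes represented by loops of length $O(u\log g)$. Isotropic subspaces have dimension at most $g$, so two of these loops have odd intersection number.

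Among pairs of closed geodesics with odd intersection number, take a pair $\alpha,\beta$ of least total length. Both are simple: otherwise one of them splits into two shorter loops, one of which has odd intersection with the other geodesic. They also meet only once. Indeed, two intersection points would cut them into four arcs, the shortest being, say, $a\subset\alpha$. Closing up the two arcs of $\beta$ with $a$ gives two loops with corners, each no longer than $\beta$, and one of them has odd intersection with $\alpha$. This contradicts minimality. The boundary of a thin neighborhood of $\alpha\cup\beta$ is now an essential separating simple curve, whose geodesic has length at most $2\ell(\alpha)+2\ell(\beta)=O(u\log g)$.
\end{proof}

\subsection{Weil-Petersson volumes}
Let $V_{h,n}(x)$ be the volume of the moduli space $\M_{h,n}(x)$ of surfaces of genus $h$ with boundary lengths $x=(x_1,\dots,x_n)$. Put $V_{h,n}=V_{h,n}(0)$ and $V_g=V_{g,0}$. We use orbifold volumes, so that
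\[
V_{1,1}(y)=\frac{y^2+4\pi^2}{48}.
\]
(Authors who write $24$ here put a factor $1/2$ for each torus into the next formula.)

\begin{thm*}[Mirzakhani's integration formula \cite{Mirz07}]
Let $(\gamma_1,\dots,\gamma_n)$ be an ordered multicurve on a closed or bordered surface, and let $F$ be a function of the hyperbolic pieces obtained by cutting along it. The sum of $F$ over the mapping class group orbit of the multicurve has integral over moduli space equal to
\[
c\int_{\R_+^n}\Big(\int F\Big)\,x_1\cdots x_n\,dx.
\]
The inner integral is over the product of the moduli spaces of the pieces, with $\ell_{\gamma_i}=x_i$. The constant $c\in(0,1]$ depends only on the topological type. It equals $1$ if the $\gamma_i$ bound disjoint tori and the remaining piece has genus at least $2$.
\end{thm*}

For $d\in\N^n$ let $[d]_h$ be the coefficients defined by
\begin{equation}\label{coef}
V_{h,n}(x)=\sum_{d}[d]_h\prod_{i=1}^n\frac{(x_i/2)^{2d_i}}{(2d_i+1)!}.
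\end{equation}
They are symmetric in $d$ and satisfy $0\le[d]_h\le V_{h,n}$ (see \cite[Sections 2 and 3]{MZ}). With $\phi(x)=\sinh(x/2)/(x/2)\le e^{x/2}$, we have \cite[Lemma 22]{NWX}
\begin{equation}\label{sinh}
1-C_n\frac{x_1^2+\dots+x_n^2}{h}\le\frac{V_{h,n}(x)}{V_{h,n}\prod_i\phi(x_i)}\le1,
\end{equation}
where the upper bound is immediate from \eqref{coef}.

\begin{thm*}[Mirzakhani-Zograf {\cite[Theorem 1.2]{MZ}}]
There are a constant $C>0$ and polynomials $c_i$ of degree $2i$ such that, for fixed $n\ge0$ and $k\ge1$,
\begin{equation}\label{mz}
V_{h,n}=C\,\frac{(2h-3+n)!\,(4\pi^2)^{2h-3+n}}{\sqrt h}\Big(1+\sum_{i=1}^k\frac{c_i(n)}{h^i}+O(h^{-k-1})\Big).
\end{equation}
\end{thm*}

We set $\kappa=1/(8\pi^2g)$. By \eqref{mz}, $V_{g-j,j}=\kappa^jV_g(1+O(1/g))$ for fixed $j$. Also, if $g-h$, $g-h'$, $n$ and $n'$ are bounded, then
\begin{equation}\label{ratio}
V_{h',n'}\asymp g^{(2h'+n')-(2h+n)}V_{h,n}.
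\end{equation}
Put $w(r)=(4\pi^2)^r(r-1)!/\sqrt r$. Then $V_{h,n}\asymp w(2h-2+n)$ for fixed $n$. The inequality $V_{h-1,n+4}\le V_{h,n+2}$ (see \cite[recursion (Ia)]{MZ}) reduces any $n$ to $n\le3$, so
\begin{equation}\label{unif}
V_{h,n}\le Cw(2h-2+n)\quad\text{for all }h,n,
\end{equation}
with $C$ universal. For fixed $q$ and $m$ we also have
\begin{equation}\label{sum}
\sum_{\substack{r_1+\dots+r_q=r\\1\le r_i\le r-m}}w(r_1)\cdots w(r_q)=O\big(r^{-m}w(r)\big).
\end{equation}
For $q=2$ this follows from $w(j)w(r-j)\le\sqrt2\,w(r)\big/\big((r-1)\binom{r-2}{j-1}\big)$. The general case follows by induction, grouping all parts but the largest.

For a simple multigeodesic $\gamma\subset X$, let $B$ be a piece of largest area of $X$ cut along $\gamma$. Put $m(\gamma)=2g-2-|\chi(B)|$ and $b(\gamma)=\ell(\partial B)$. The following bounds are variants of those in \cite{Mirz13,NWX}.

\begin{lemma}\label{l-first}
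Fix $n$, $m$ and $c$, and consider simple multigeodesics $\gamma$ with at most $n$ components and length at most $c\log g$.
\begin{enumerate}
\item The expected number with $m(\gamma)=m$ and $b(\gamma)\le b$ is $O^*(e^{b/2}g^{-m})$.
\item The expected number with $m(\gamma)\ge m$ is $O^*(g^{c-m})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the integration formula. Integrating $\prod x_i$ over the lengths contributes $O^*(1)$. In (1) there are boundedly many topological types. The largest piece contributes $O(e^{b/2}g^{-m}V_g)$ by \eqref{sinh} and \eqref{ratio}. The other pieces have bounded complexity, so their volume polynomials are $O^*(1)$.

In (2) there are at most $n+1$ pieces, and boundedly many types for each list of their Euler characteristics. The factors $\phi$ in \eqref{sinh} have product at most $e^{\ell(\gamma)}\le g^c$. We conclude by \eqref{unif} and \eqref{sum}.
\end{proof}

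\section{Differences of volumes}\label{sec-diff}

Cutting off a torus lowers the genus by one and adds a boundary component. To first order, this multiplies the volume by $\kappa\phi(y)$. In this section we show that the $k$-th order difference between these two operations gains a factor $g^{-k/2}$.

For $d\in\N^n$ with $n\ge0$, and $e\in\N^k$, define
\[
\Delta_h(d;e)=\sum_{K\subset[k]}(-\kappa)^{-|K|}\,[d,e_K]_{h-|K|},
\]
where $e_K=(e_i)_{i\in K}$ and $[\emptyset]_h=V_h$. We call the entries of $d$ \emph{fixed} and those of $e$ \emph{optional}. We write $|d|$ and $|e|$ for their sums.

\begin{proposition}\label{p-diff}
If $n$, $k$ and $g-h\ge0$ are fixed, then for all $d$ and $e$,
\[
|\Delta_h(d;e)|\le C(1+|d|+|e|)^C\,g^{-k/2}\,V_{h,n}.
\]
\end{proposition}

\begin{proof}
We write $\lesssim$ for inequalities up to a factor $C(1+|d|+|e|)^C$. We use induction on $k$, for all $n$ and $g-h$ at once. The case $k=0$ is $[d]_h\le V_{h,n}$. Let $k\ge1$. With $e'=(e_1,\dots,e_{k-1})$ we have
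\begin{equation}\label{split}
\Delta_h(d;e)=\Delta_h(d;e')-\kappa^{-1}\Delta_{h-1}(d,e_k;e'),
\end{equation}
and $\kappa^{-1}V_{h-1,n+1}\asymp V_{h,n}$. So the induction hypothesis already gives the weaker bound
\begin{equation}\label{weak}
|\Delta_h(d;e)|\lesssim g^{-(j-1)/2}V_{h,n}\qquad(e\in\N^j,\ j\le k).
\end{equation}

\medskip\noindent\underline{Step 1: all entries zero.} We have $\Delta_h(0;0)=V_{h,n}\sum_s(-1)^s\binom ksF(s)$, where
\[
F(s)=\frac{V_{h-s,n+s}}{\kappa^sV_{h,n}}=\sqrt{\frac h{h-s}}\ \prod_{j=0}^{s-1}\frac{2g}{2h-3+n-j}\cdot\frac{1+\sum_{i\le k}c_i(n+s)(h-s)^{-i}}{1+\sum_{i\le k}c_i(n)h^{-i}}+O(g^{-k-1})
\]
by \eqref{mz}. Each of the three factors has an expansion in powers of $1/g$ whose $i$-th coefficient is a polynomial in $s$ of degree at most $2i$. For the product over $j$, this holds because the $i$-th coefficient of its logarithm has degree $i+1$. So $F$ has the same property. A $k$-th difference annihilates polynomials of degree less than $k$, and hence $\Delta_h(0;0)=O(g^{-k/2}V_{h,n})$.

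\medskip\noindent\underline{Step 2: changing a fixed entry.} Let $n\ge1$ and $d^+=(d_1+1,d_2,\dots,d_n)$. We claim that
\begin{equation}\label{step}
|\Delta_h(d;e)-\Delta_h(d^+;e)|\lesssim g^{-(j+1)/2}V_{h,n}\qquad(e\in\N^j,\ j\le k).
\end{equation}
Mirzakhani's recursion \cite[recursion (III) and Lemma 2.1]{MZ}, applied to $d$ and to $d^+$, gives
\begin{multline*}
[d]_h-[d^+]_h=\sum_{l\ge0}u_l\Bigg(8\sum_{i=2}^n(2d_i+1)\,[d_1+d_i+l-1,(d_\nu)_{\nu\ne1,i}]_h\\
+16\sum_{p+q=l+d_1-2}\bigg([p,q,d_2,\dots,d_n]_{h-1}+\sum_{\substack{h'+h''=h\\I\sqcup J=\{2,\dots,n\}}}[p,d_I]_{h'}[q,d_J]_{h''}\bigg)\Bigg).
\end{multline*}
Here the $u_l=O(4^{-l})$ are universal constants, and terms with a negative entry or an unstable type are zero. Apply this identity to each $[d,e_K]_{h-|K|}$ and sum over $K$. The sums over $l,p,q$ affect only the polynomial factor hidden in $\lesssim$. Using \eqref{ratio}, we estimate the terms as follows.

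\emph{The entry $d_1$ merges with a fixed entry, or is replaced by $p,q$ in genus one less.} The sum over $K$ gives a $\Delta_h$ with $n-1$ fixed entries, or a $\Delta_{h-1}$ with $n+1$ fixed entries. There are still $j$ optional entries. By \eqref{weak} the result is $\lesssim g^{-1-(j-1)/2}V_{h,n}$.

\emph{The entry $d_1$ merges with $e_i$.} Only sets $K\ni i$ contribute. They give $-\kappa^{-1}$ times a $\Delta_{h-1}$ with $n$ fixed and $j-1$ optional entries. By the induction hypothesis this is $\lesssim g^{-1-(j-1)/2}V_{h,n}$.

\emph{Products in which one factor has $|\chi|=r\le k$.} Fix that factor, which is bounded and has boundedly many possible types. Say it has genus $h'$ and uses $|I|$ fixed and $i$ optional entries. Then $r=2h'-1+|I|+i\ge1$, so $i\le r+1$. Summing the other factor over the rest of $K$ gives $(-\kappa)^{-i}$ times a $\Delta_{h-h'-i}$ with $n-|I|$ fixed and $j-i$ optional entries. Since $\kappa^{-i}V_{h-h'-i,n-|I|}\asymp g^{-r-1}V_{h,n}$, the bound \eqref{weak} shows that the result is
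\[
\lesssim g^{-r-1-(j-i-1)/2}V_{h,n}\le g^{-(j+r)/2}V_{h,n}.
\]

\emph{Products in which both factors have $|\chi|>k$.} For each $K$ separately, \eqref{unif} and \eqref{sum} show that these contribute $\lesssim g^{-k-1}V_{h,n}$.

This proves \eqref{step}.

\medskip\noindent\underline{Step 3: conclusion.} Let $e\in\N^k$. By \eqref{step} with $j=k$ and symmetry, lowering a fixed entry by one changes $\Delta_h(d;e)$ by $\lesssim g^{-k/2}V_{h,n}$. The same holds for an optional entry, by \eqref{split} and \eqref{step} with $j=k-1$. After $|d|+|e|$ such changes we reach the case of Step 1.
\end{proof}

\begin{corollary}\label{c-diff}
Fix $n$, $k$, $g-h\ge0$ and $c$. For $x\in[0,c\log g]^n$ and $y\in[0,c\log g]^k$,
\[
\sum_{K\subset[k]}(-\kappa)^{-|K|}\,V_{h-|K|,n+|K|}(x,y_K)\prod_{i\notin K}\phi(y_i)=O^*\Big(g^{-k/2}\,V_{h,n}(x)\prod_{i=1}^k\phi(y_i)\Big).
\]
\end{corollary}

\begin{proof}
By \eqref{coef}, the left side equals
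\[
\sum_{d,e}\Delta_h(d;e)\prod_i\frac{(x_i/2)^{2d_i}}{(2d_i+1)!}\prod_i\frac{(y_i/2)^{2e_i}}{(2e_i+1)!}.
\]
Apply Proposition \ref{p-diff}, the bound $\sum_{d\ge0}(1+d)^C\frac{(x/2)^{2d}}{(2d+1)!}\le C'(1+x)^{C'}\phi(x)$, and the lower bound in \eqref{sinh}.
\end{proof}

\section{Central moments of the number of tori}\label{sec-mom}

Fix $\sigma\in(0,1/10]$. Let $L\le(2+\sigma/4)\log g$, let $I\subset[0,L]$ be a Borel set, and put
\[
\theta=\max\{1,e^{L/2}/g\}\le g^{\sigma/8}.
\]
A torus $T$ is \emph{admissible} if $\ell(\partial T)\in I$ and all its simple closed geodesics, boundary included, have length at least $\sigma\log g$. Let $N(X)$ be the number of admissible tori in $X$ whose boundary crosses no short geodesic of $X$. Let $v(y)$ be the volume of the set of admissible tori in $\M_{1,1}(y)$, and put
\[
\lambda=\kappa\int_0^\infty v(y)\phi(y)\,y\,dy=O^*(\theta).
\]
The $k$-th central moment of the Poisson law of mean $\lambda$ is $\mu_k(\lambda)=\sum_\pi\lambda^{|\pi|}$. Here $\pi$ runs over the partitions of $[k]$ without singletons, and $|\pi|\le k/2$ is the number of blocks.

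\begin{proposition}\label{p-mom}
For fixed $k\ge1$ and $\sigma$, uniformly in $L$ and $I$,
\[
\E\big[(N-\lambda)^k\big]=\mu_k(\lambda)+O^*\big(g^{-\sigma/4}\theta^{k/2}\big).
\]
\end{proposition}

\begin{proof}
For a hyperbolic surface $B$, let $Z_j(B)$ be the number of ordered $j$-tuples of pairwise disjoint admissible tori in $B$. By the integration formula, for large $h$ the average of $Z_j$ over $\M_{h,n}(x)$ is
\begin{equation}\label{avZ}
\frac1{V_{h,n}(x)}\int V_{h-j,n+j}(x,y)\prod_{i=1}^jv(y_i)\,y_i\,dy_i.
\end{equation}
In particular, \eqref{sinh} and \eqref{mz} give
\begin{equation}\label{EZ}
\E[Z_j]=\lambda^j\big(1+O^*(1/g)\big).
\end{equation}

\medskip\noindent\underline{Step 1: configurations.} A \emph{configuration} $\omega$ on $J\subset[k]$ consists of admissible tori $(T_i)_{i\in J}$, not necessarily distinct, and a set $\sS$ of short geodesics, subject to two conditions:
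\begin{itemize}
\item[(a)] every geodesic in $\sS$ crosses some $\partial T_i$;
\item[(b)] for each $i$, if $W_i$ is the span of the component of $\bigcup_jT_j$ containing $T_i$, then $\partial T_i$ crosses no short geodesic contained in $W_i$.
\end{itemize}
Its sign is $\varepsilon(\omega)=(-1)^{|\sS|}$. Fix the tori. If no short geodesic crosses their boundaries, there is exactly one configuration, with $\sS=\emptyset$. Otherwise, either there is none or the signs sum to zero. Hence
\begin{equation}\label{expand}
(N-\lambda)^k=\sum_{J\subset[k]}(-\lambda)^{k-|J|}\sum_{\omega\text{ on }J}\varepsilon(\omega).
\end{equation}

The surface $X$ contains at most $g^4$ admissible tori. By the collar lemma, at most $kL/(2\arcsinh1)$ short geodesics cross the boundaries of $k$ given ones, which leaves at most $g^k$ choices for $\sS$. So the absolute values of the terms of \eqref{expand} sum to $O(g^{5k})$. Moreover, the \emph{curves} of a configuration, by which we mean the $\partial T_i$ and the elements of $\sS$, have total length at most $2kL\le5k\log g$.

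The \emph{members} of $\omega$ are its distinct tori and the elements of $\sS$. The components of their union are the \emph{clusters}. Every cluster contains a torus. A cluster is \emph{lonely} if it is a single torus carrying one index, \emph{repeated} if it is a single torus carrying several indices, and \emph{tangled} if it has at least two members. Two members meet only if their curves cross, since an admissible torus contains no short geodesic. So the curves of a cluster have connected union.

Let $Y$ be the union of the spans of the clusters that are not lonely, and put $M=20k$. We call $\omega$ \emph{small} if $X\setminus Y$ has a component with $|\chi|\ge2g-2-M$. This component is then unique, and we denote its closure by $B$.

\medskip\noindent\underline{Step 2: only small configurations matter.} Suppose that $X$ carries a configuration that is not small. We claim that $X$ has a simple multigeodesic $\gamma$ with at most $3kM$ components, length at most $10k\log g$, and $m(\gamma)\ge M$.

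If the spans making up $Y$ all have $|\chi|<M$, take the union of their boundaries. Otherwise some tangled cluster has a span with $|\chi|\ge M$. Start with one of its tori, $Z$. As long as $Z$ is not the whole span, some curve of the cluster crosses $\partial Z$. Indeed, if none did, all these curves would lie in the interior of $Z$, and then so would the tori. Take an arc $a$ of this curve outside $Z$ and replace $Z$ by $\spn{Z\cup a}$. The arcs used in successive steps do not overlap. By \eqref{arc} we reach a subsurface with $|\chi|=M$ and boundary length at most $10k\log g$, and we take $\gamma$ to be its boundary.

By Lemma \ref{l-first}(2), such a $\gamma$ exists with probability $O^*(g^{-10k})$. So the configurations that are not small contribute $O^*(g^{-5k})$ to the expectation of \eqref{expand}.

\medskip\noindent\underline{Step 3: cancellation.} In a small configuration, each lonely torus lies in the closure of a component of $X\setminus Y$. Call it \emph{free} if it lies in $B$. A \emph{core} is a small configuration without free tori.

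Deleting the free tori of a small configuration leaves a core with the same $Y$, $B$ and sign. Conversely, we may add to a core any pairwise disjoint admissible tori in $B$, carrying distinct new indices. They lie in the interior of $B$, and they are exactly the free tori of the resulting small configuration. So the small configurations contribute to \eqref{expand} the sum
\begin{equation}\label{cores}
\sum_{J\subset[k]}\ \sum_{\omega\text{ core on }J}\varepsilon(\omega)\,D_{k-|J|}(B),\qquad D_r(B)=\sum_{K\subset[r]}(-\lambda)^{r-|K|}Z_{|K|}(B).
\end{equation}

Let $B$ have genus $h$ and boundary lengths $x\in\R_+^n$. Then $n\le3M$, $g-h\le2M$ and $x_i\le10k\log g$. The cores with a given $B$, and their signs, depend only on the intrinsic geometry of
\[
Y^+=\overline{X\setminus B},
\]
since all the spans and short geodesics in their definition lie in $Y^+$. Apply the integration formula to $\partial B$. It shows that, in the expectation of \eqref{cores}, we may replace $D_r(B)$ by its average over $\M_{h,n}(x)$. By \eqref{avZ} this average is
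\[
\frac{(-\kappa)^r}{V_{h,n}(x)}\int\sum_{K\subset[r]}(-\kappa)^{-|K|}V_{h-|K|,n+|K|}(x,y_K)\prod_{i\notin K}\phi(y_i)\ \prod_{i=1}^rv(y_i)\,y_i\,dy_i.
\]
It equals $1$ for $r=0$. For $r\ge1$ it is $O^*(g^{-r/2}\lambda^r)=O^*(g^{-1/4})$, by Corollary \ref{c-diff}. Therefore
\begin{equation}\label{reduced}
\E\big[(N-\lambda)^k\big]=\E\Big[\sum_{\omega\text{ core on }[k]}\varepsilon(\omega)\Big]+O^*\Big(g^{-1/4}\sum_{J\subset[k]}\E[\#\text{cores on }J]\Big)+O^*(g^{-5k}).
\end{equation}

\medskip\noindent\underline{Step 4: cores without tangled clusters.} In such a core $\sS=\emptyset$, and $Y$ is a union of disjoint tori. So $X\setminus Y$ is connected, and there is no lonely torus. These cores correspond exactly to partitions $\pi$ of $J$ without singletons, together with disjoint admissible tori assigned to the blocks. Their sign is $+1$. By \eqref{EZ}, their expected number is
\[
\mu_{|J|}(\lambda)\big(1+O^*(1/g)\big)=O^*(\theta^{k/2}).
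\]

\medskip\noindent\underline{Step 5: cores with a tangled cluster.} In view of \eqref{reduced} and Step 4, it remains to show that the expected number of these is $O^*(g^{-\sigma/4}\theta^{k/2})$. For a subsurface $Z$ put
\[
\wt(Z)=e^{\ell(\partial Z)/2}g^{-|\chi(Z)|}.
\]
An admissible torus has weight at most $\theta$.

Order the members of a tangled cluster so that the first is a torus and the curve of each later one crosses an earlier curve. Add them one at a time, taking spans. A new member either lies in the current span $Z$, which is then unchanged, or its curve crosses $\partial Z$. In the latter case the weight is multiplied by at most
\[
\max\big\{e^{L/2}g^{-2},\ e^{L/2}g^{-1-\sigma/2},\ e^{L/3}g^{-1}\big\}
\]
for a torus, by Lemma \ref{l-grow}, and by at most $e^{2\arcsinh1}/g$ for a short geodesic. Both factors are at most $\theta g^{-\sigma/2}<1$. The latter case does occur for the second member. So the span of a tangled cluster has weight at most $\theta^2g^{-\sigma/2}\le g^{-\sigma/4}$.

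There are at most $k/2$ repeated clusters. The spans making up $Y$ lie in $Y^+$ and have disjoint interiors, and $\partial Y^+$ is contained in the union of their boundaries. Hence
\begin{equation}\label{weight}
\wt(Y^+)\le g^{-\sigma/4}\theta^{k/2}.
\end{equation}

Associate with the core the simple multigeodesic $\gamma$ formed by $\partial B$ and the boundaries of the $W_i$ from condition (b). It lies in $Y^+$, has at most $3M$ components, and has length at most $13k\log g$. Its largest complementary piece is $B$, so $m(\gamma)\le M$ and $e^{b(\gamma)/2}g^{-m(\gamma)}=\wt(Y^+)$. By Lemma \ref{l-first}(1), the expected number of such multigeodesics satisfying \eqref{weight} is $O^*(g^{-\sigma/4}\theta^{k/2})$.

Finally, each $\gamma$ comes from $O^*(1)$ cores. Each $W_i$ is one of the boundedly many pieces cut out by $\gamma$, and $|\chi(W_i)|\le M$. By condition (b) and Lemma \ref{l-count}, there are $O^*(1)$ choices for $T_i$ in $W_i$. The set $\sS$ is chosen among the at most $3M$ short geodesics in $Y^+$. This completes the proof.
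\end{proof}

\section{Proofs of Theorems \ref{mt-1} and \ref{mt-2}}\label{sec-proof}

For a Borel set $I\subset[0,L]$ let $\sN(I)$ be the number of separating simple closed geodesics with length in $I$, and put
\[
\Lambda(I)=\kappa\int_IV_{1,1}(y)\phi(y)\,y\,dy=\frac1{192\pi^2g}\int_I(y^2+4\pi^2)\sinh(y/2)\,dy.
\]
For $L\le2\log g$, the integration formula gives
\begin{equation}\label{first}
\E[\sN(I)]=\Lambda(I)\big(1+O^*(1/g)\big)+O(e^L/g^3).
\end{equation}
The first term counts the curves that bound a torus, by \eqref{sinh} and \eqref{mz}. For the other curves both sides have $|\chi|\ge3$, and we use \eqref{unif}, \eqref{sum} and $y\phi(y)^2\le e^y$.

Next we compare $\Lambda(I)$ with the number $\lambda$ of Section \ref{sec-mom}. By the integration formula, the tori in $\M_{1,1}(y)$ with an interior simple closed geodesic shorter than $\sigma\log g$ have volume at most $(\sigma\log g)^2/2$. For $y\ge\log g$ this is at most $24\sigma^2V_{1,1}(y)$. Since $\Lambda([0,\log g])\to0$, we get, uniformly in $I$,
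\begin{equation}\label{compare}
(1-24\sigma^2)\Lambda(I)-o(1)\le\lambda\le\Lambda(I).
\end{equation}

\begin{proof}[Proof of Theorem \ref{mt-2}]
(1) Let $A\subset\R$ be a finite union of intervals that is bounded above. Put $I=(a_g+A)\cap[0,\infty)$ and $\nu(A)=\int_A\frac12e^{x/2}dx$. For large $g$ we may take $L=2\log g$, so that $\theta=1$. Since $e^{a_g/2}=48\pi^2g/(\log g)^2$, we have $\Lambda(I)\to\nu(A)$. By \eqref{first}, $\E[\sN(I)]\to\nu(A)$.

Fix $\sigma$. Along any subsequence on which $\lambda$ converges, Proposition \ref{p-mom} shows that all moments of $N$ converge to those of the Poisson law with the limiting mean. That law is determined by its moments. So the total variation distance between the law of $N$ and the Poisson law of mean $\lambda$ tends to $0$.

Also $N\le\sN(I)$, and $\E[N]=\lambda+o(1)$ by the case $k=1$ of the proposition. By \eqref{compare},
\[
\Prob\big(\sN(I)\ne N\big)\le\E[\sN(I)-N]\le24\sigma^2\nu(A)+o(1).
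\]
So the law of $\sN(I)$ is within $48\sigma^2\nu(A)+o(1)$ of the Poisson law of mean $\nu(A)$. As $\sigma$ is arbitrary, it converges to that law. In particular,
\begin{equation}\label{void}
\Prob\big(\sN(I)=0\big)\longrightarrow e^{-\nu(A)}.
\end{equation}
Convergence of means and void probabilities on finite unions of bounded intervals implies convergence to the Poisson process, by Kallenberg's criterion \cite[Chapter 16]{Kal}.

\medskip
(2) Let $L=a_g-x$, which we may assume to be positive. Then $L\le2\log g$, and \eqref{first} gives
\[
\Prob(\lss\le L)\le\E[\sN([0,L])]=O\big((\log g)^2e^{L/2}/g\big)=O(e^{-x/2}).
\]

\medskip
(3) Take $\sigma=1/10$ and $L_0=(2+\frac1{40})\log g$. Let $C_0\ge3$ be as in Lemma \ref{l-det}, and fix an integer $k\ge80C_0t$. Put $L=a_g+x$. There are three cases.

\medskip\noindent\underline{Case 1: $L\le L_0$.} Take $I=[0,L]$. Then $\Lambda(I)\asymp e^{x/2}$, so $\lambda\asymp e^{x/2}$ by \eqref{compare}. Also $\theta=O(e^{x/2})$. If $\lss>L$ then $N=0$. So Markov's inequality and Proposition \ref{p-mom} give
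\[
\Prob(\lss>L)\le\lambda^{-2k}\,\E\big[(N-\lambda)^{2k}\big]=O(e^{-kx/2})=O(e^{-tx}).
\]

\medskip\noindent\underline{Case 2: $L_0<L\le C_0\log g$.} We have $L_0-a_g\ge\frac1{40}\log g$ and $x\le C_0\log g$. By Case 1 at $L_0$,
\[
\Prob(\lss>L)\le\Prob(\lss>L_0)=O(g^{-k/80})=O(e^{-tx}).
\]

\medskip\noindent\underline{Case 3: $L=C_0u\log g$ with $u>1$.} Put $j=\lfloor g/2\rfloor+1$. If $\lss(X)>L$, then by Lemma \ref{l-det} there are $j$ simple closed geodesics shorter than $e^{-u}$ that are independent in $H_1(X;\Z/2)$. They are disjoint and their complement is connected, so they form a multicurve of a single topological type. By the integration formula, the upper bound in \eqref{sinh}, and \eqref{unif},
\[
\Prob(\lss>L)\le\frac{V_{g-j,2j}}{V_g}\Big(\int_0^{e^{-u}}y\phi(y)^2dy\Big)^j\le Ce^{-ug/2},
\]
with $C$ universal. As soon as $g\ge2tC_0\log g$, this is at most $Ce^{-tL}\le Ce^{-tx}$.
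\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-1}]
Taking $A=(-\infty,x]$ in \eqref{void} gives the first limit. In other words, $\lss-a_g$ converges in distribution to $2\log\xi$, where $\xi$ is an exponential random variable of mean $1$.

By parts (2) and (3) of Theorem \ref{mt-2}, $\E[e^{t(\lss-a_g)}]$ stays bounded as $g\to\infty$ for every $t>-1/2$. This range is open, so the variables $e^{t(\lss-a_g)}$ are uniformly integrable for large $g$. Their expectations therefore converge to
\[
\mathbb E[\xi^{2t}]=\int_0^\infty s^{2t}e^{-s}ds=\Gamma(1+2t).
\]
For $t\le-1/2$ the integral diverges, and Fatou's lemma shows that the limit is $+\infty$.

The same tail bounds make every power of $\lss-a_g$ uniformly integrable, so all moments converge. Finally, $2\log\xi$ has mean $2\Gamma'(1)=-2\gamma_E$ and variance $4(\log\Gamma)''(1)=2\pi^2/3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM22} N.~Anantharaman and L.~Monk, \emph{A high-genus asymptotic expansion of Weil-Petersson volume polynomials}, J. Math. Phys. 63 (2022); arXiv:2011.14889.

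\bibitem{AM23} N.~Anantharaman and L.~Monk, \emph{Friedman-Ramanujan functions in random hyperbolic geometry and application to spectral gaps}, arXiv:2304.02678.

\bibitem{BPS} F.~Balacheff, H.~Parlier and S.~Sabourau, \emph{Short loop decompositions of surfaces and the geometry of Jacobians}, Geom. Funct. Anal. 22 (2012); arXiv:1011.2962.

\bibitem{BS02} B.~Bollob\'as and E.~Szemer\'edi, \emph{Girth of sparse graphs}, J. Graph Theory 39 (2002).

\bibitem{Buser} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{HSWX} Y.~He, Y.~Shen, Y.~Wu and Y.~Xue, \emph{Non-simple systoles on random hyperbolic surfaces for large genus}, arXiv:2308.16447.

\bibitem{Huang} G.~Huang, \emph{The shortest figure-eight geodesics on random hyperbolic surfaces}, arXiv:2611.28633.

\bibitem{Kal} O.~Kallenberg, \emph{Foundations of modern probability}, 2nd ed., Springer, 2002.

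\bibitem{LW} M.~Lipnowski and A.~Wright, \emph{Towards optimal spectral gaps in large genus}, Ann. Probab. 52 (2024).

\bibitem{Mirz07} M.~Mirzakhani, \emph{Simple geodesics and Weil-Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).

\bibitem{Mirz13} M.~Mirzakhani, \emph{Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem{MP19} M.~Mirzakhani and B.~Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).

\bibitem{MZ} M.~Mirzakhani and P.~Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015); arXiv:1112.1151.

\bibitem{NWX} X.~Nie, Y.~Wu and Y.~Xue, \emph{Large genus asymptotics for lengths of separating closed geodesics on random surfaces}, J. Topol. 16 (2023); arXiv:2009.07538.

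\bibitem{PWX} H.~Parlier, Y.~Wu and Y.~Xue, \emph{The simple separating systole for hyperbolic surfaces of large genus}, J. Inst. Math. Jussieu 21 (2022); arXiv:2012.03718.

\bibitem{Ush} A.~Ushijima, \emph{A canonical cellular decomposition of the Teichm\"uller space of compact surfaces with boundary}, Comm. Math. Phys. 201 (1999).

\end{thebibliography}

\end{document}
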